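\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ww}{\mathbb{W}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qb}{\overline{\mathbb{Q}}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\ox}{\mathcal{O}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Periodic points on hypersurfaces]
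{The dynamical Manin--Mumford problem for hypersurfaces under regular polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we classify the hypersurfaces which contain a Zariski dense set of periodic points of a regular polynomial automorphism $f:\af^n\to\af^n$ over $\cc$. Such a hypersurface exists only if an iterate of $f$ is semiconjugate to a reversible H\'enon map of the plane, and it is then the preimage of the fixed line of a reversing involution. In particular, there is none when $n$ is odd. Over a number field, we prove the same classification for points of small canonical height.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\af^n\to\af^n$ be a polynomial automorphism over $\cc$ of degree at least $2$, and let $I_+,I_-\subset\pp^n$ be the indeterminacy loci of $f$ and $f^{-1}$. Following Sibony \cite{Si}, we call $f$ \emph{regular} if $I_+\cap I_-=\emptyset$. These maps, also called H\'enon--Sibony maps, have Zariski dense periodic points \cite{Le}. The dynamical Manin--Mumford problem asks which subvarieties inherit this property. Periodic subvarieties do, but $f$ has no periodic hypersurface. Time-reversing symmetries give other examples. Recall that an automorphism $g$ of $\af^2$ is \emph{of H\'enon type} if the degrees of its iterates are unbounded \cite{FM}.

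\begin{df}
An irreducible hypersurface $V\subset\af^n$ is a \emph{mirror} of $f$ if there are an integer $N\ge1$, a dominant polynomial map $\pi:\af^n\to\af^2$, an automorphism $g$ of H\'enon type, and a polynomial involution $\sigma$ of $\af^2$ whose fixed locus is a curve, such that
\[
\pi\circ f^N=g\circ\pi,\qquad \sigma\circ g\circ\sigma=g^{-1},\qquad V=\pi^{-1}(\Fix\sigma).
\]
\end{df}

For example, $\{x=y\}$ is a mirror of the regular automorphism
\[
f(x,y,u,v)=(x^3-y,\ x,\ u^3+xu-v,\ u).
\]
Our main result solves the problem in codimension one:

\begin{thmA}
Let $f:\af^n\to\af^n$ be a regular polynomial automorphism over $\cc$, with $n\ge3$, and let $V$ be an irreducible hypersurface. Then the periodic points of $f$ are Zariski dense in $V$ if and only if $V$ is a mirror of $f$. In this case $\deg f=\deg f^{-1}$ and $n$ is even.
\end{thmA}

For $n=2$, this classification was conjectured by Dujardin \& Favre \cite{DF}, who showed that the Jacobian must have modulus one. Gauthier \& Zhang \cite{GZ} have recently proved the conjecture. We know of no earlier classification for $n\ge3$. Note that the plane factor $\pi$ is part of the conclusion: nothing is assumed about $f$ beyond regularity. We do not treat subvarieties of higher codimension.

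Over a number field, we also obtain the Bogomolov property for Kawaguchi's canonical height $\widehat h_f$ \cite{K}, whose zeros are the periodic points:

\begin{thmB}
Let $f$ and $V$ be as in Theorem~A and defined over a number field. If $V$ is not a mirror of $f$, then there is an $\epsilon>0$ such that
\[
\{x\in V(\qb)~|~\widehat h_f(x)<\epsilon\}
\]
is not Zariski dense in $V$. This applies to every $V$ if $n$ is odd or $\deg f\ne\deg f^{-1}$.
\end{thmB}

Choose $a,b\ge1$ with $\deg f^a=\deg f^{-b}$, and put
\[
F=f^a\times f^{-b}:\af^{2n}\to\af^{2n},\qquad \Delta=\{(x,x)~|~x\in V\}.
\]
We follow the plan that Gauthier \& Zhang use in the plane: show that the $F$-orbit of $\Delta$ is not Zariski dense, and extract the symmetry from its closure. The second half is the following statement.

\begin{thmC}
Let $f$ and $V$ be as in Theorem~A. If $\Delta$ lies in a proper $F$-periodic closed subset of $\af^{2n}$, then $\deg f=\deg f^{-1}$, $n$ is even, and $V$ is a mirror of $f$.
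\end{thmC}

In \cite{GZ}, the first half comes from a relation between the two B\"ottcher coordinates and from Xie's algebraicity criterion \cite{X}. For $n\ge3$, at least one of the two Green functions is not pluriharmonic near infinity, and the loci $I_\pm$ carry their own dynamics. We use instead a weighted form of Lee's adelic metric \cite{Le}, which combines $f$ and $f^{-1}$ into one sequence of morphisms. In Section~3, we find weights for which a component of $V$ at infinity dominates $I_-\times I_+$. In Sections~4 and 5, we show that this component is preperiodic, by reduction to the Bogomolov conjecture for tori. In Section~6, we show that $V$ meets many stable manifolds at infinity along curves, and we construct a polynomial which vanishes on the orbit of $\Delta$. Stable manifolds at infinity play a similar role in the work of Dujardin, Favre \& Ruggiero \cite{DFR} on polynomial endomorphisms of the plane. We prove Theorem~C in Section~7, and Theorems A and B in Section~8.

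\section{Preliminaries}

\subsection{Notations} Throughout the paper, $n\ge3$.\\

\begin{tabular}{l@{\quad}l}
$d_+,d_-$ & the degrees of $f$ and $f^{-1}$\\
$p,q$ & $\dim I_-+1$ and $\dim I_++1$\\
$\widehat I_\pm$ & the affine cone in $\af^n$ over $I_\pm$\\
$D$ & the common value $d_+^a=d_-^b$\\
$\Gamma_m$ & the subvariety $F^m(\Delta)$ of $\af^{2n}$\\
$e$ & the integer $n-2$\\
$\deg U$ & the degree of the projective closure of $U$\\
$\sum_v$ & the sum over the places of a number field, with the\\
 & weights that define the absolute Weil height $h$
\end{tabular}

\subsection{Regular automorphisms}

We refer to \cite{Si,DS} for the following facts. The iterates of $f$ are regular, with the same loci $I_\pm$, and $\deg f^{\pm m}=d_\pm^m$. The map $f^{\pm1}$ sends the hyperplane at infinity, minus $I_\pm$, onto $I_\mp$. So $I_\mp$ is irreducible, and $f^{\pm1}$ restricts to a polarized endomorphism of it. We have
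\[
p+q=n,\qquad d_+^p=d_-^q.
\]
At each place $v$, the Green functions $G_v^\pm=\lim d_\pm^{-m}\log^+|f^{\pm m}|_v$ satisfy
\begin{equation}\label{green}
G_v^\pm\circ f=d_\pm^{\pm1}G_v^\pm,\qquad \max(G_v^+,G_v^-)=\log^+|x|_v+O_v(1),
\end{equation}
and $\widehat h_f=\sum_v(G_v^++G_v^-)$ \cite[Theorems A, B]{K}. The error term is bounded in terms of the coefficients of $f^{\pm1}$ and of a Nullstellensatz identity expressing $I_+\cap I_-=\emptyset$. It vanishes at places of good reduction, also over function fields, and it is locally uniform in families. Over $\cc$ we drop the index $v$. Then $G^\pm$ is continuous and plurisubharmonic, and $G^\pm-\log^+|x|$ extends continuously to $\pp^n\setminus I_\pm$.

\subsection{Small points}

We say that a variety \emph{has small points} for a height if, for every $\epsilon>0$, its points of height less than $\epsilon$ are Zariski dense. An adelic $\qq$-line bundle is \emph{nef} if it is a uniform limit of nef Hermitian models. Intersection numbers of nef adelic line bundles are nonnegative.

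\begin{thm}\label{arith}
Let $X$ be a projective variety of dimension $k$ over a number field, and let $\ol L,\ol M,\ol N$ be nef adelic $\qq$-line bundles on $X$ with $L$ ample.
\begin{enumerate}
\item {\rm (Zhang \cite[Theorem 1.10]{Z1})} $X$ has small points for $\ol L$ if and only if $\ol L^{k+1}=0$.
\item {\rm (Chambert-Loir \& Thuillier \cite[Th\'eor\`eme 1.4]{CT})} If $\ol L$ is given by a divisor $\partial$ with Green functions $G_v$, then
\[
\ol L^{k+1}=\ol L^k\cdot\partial+\sum_v\int G_v\,c_1(\ol L)_v^k.
\]
\item {\rm (Yuan \cite[Theorem 2.2]{Y}, \cite[Theorem 5.2.2]{YZ})} If $\ol N^{k+1}>(k+1)\ol N^k\cdot\ol M$, then a multiple of $\ol N-\ol M$ has a nonzero section of norm at most $1$ at every place.
\end{enumerate}
\end{thm}

\subsection{Periodic subvarieties}

We call an irreducible subvariety $U\subset\af^n$ \emph{bounded} if $\sup_{m\in\zz}\deg f^{Nm}(U)<\infty$ for some $N\ge1$. Periodic subvarieties are bounded.

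\begin{lem}\label{bounded}
The dimension of a bounded subvariety is divisible by $n/\gcd(p,q)\ge2$. Hence a bounded subvariety has no bounded subvariety of codimension one. In particular, no hypersurface of $\af^n$ is bounded.
\end{lem}
\begin{proof}
For $U$ of dimension $k$, let $c_i=\int_U(dd^cG^+)^i\wedge(dd^cG^-)^{k-i}$. Up to bounded terms, $G^++G^-$ lies between $\log^+|x|$ and $2\log^+|x|$. By comparison of Monge--Amp\`ere masses, $\deg U\le\sum\binom ki c_i\le2^k\deg U$. Applying this to $f^m(U)$, we get
\begin{equation}\label{growth}
\deg f^m(U)\asymp\sum_i c_i\,(d_+^i/d_-^{k-i})^m\qquad(m\in\zz).
\end{equation}
If $U$ is bounded, then $d_+^i=d_-^{k-i}$ for some $i$. Since $d_+^p=d_-^q$, this means $in=kp$.
\end{proof}

\begin{lem}\label{periodic}
Let $U\subset\af^n$ be an irreducible periodic subvariety. Then
\begin{enumerate}
\item the periodic points of $f$ are Zariski dense in $U$;
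\item every invertible regular function on $U$ is constant.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $f(U)=U$.

(1) We use Fakhruddin's lifting argument \cite{Fa}, as Lee \cite{Le} does for $U=\af^n$. Let $U'\subsetneq U$ be closed. Spread out $f$, $U'$ and the smooth locus of $U$ over a regular finitely generated ring $R$, so that all reductions of $f$ are regular and the model $\mathcal U$ of the smooth locus is smooth and invariant. A closed point of $\mathcal U$ outside the closure of $U'$ has finite residue field, so it lies in the fixed scheme of some $f^m$. This scheme is locally defined by $\dim U$ equations, so its components have dimension at least $\dim R$. Its fibers over $R$ are finite, because a point at infinity of a fiber would lie in $I_+\cap I_-$. So a component through our point dominates $\Spec R$. It gives a periodic point of $U\setminus U'$.

(2) The map $f^*$ is an automorphism of the lattice $\Lambda=\ox(U)^*/\cc^*$. For $A\in\Lambda$, let $|A|$ be the degree of its polar divisor on the normalization of the projective closure of $U$. This is a weighted $\ell^1$-norm of $\dv A$. Suppose that $A$ is not constant. For very general $\lambda$, the hypersurface $U_\lambda=\{A=\lambda\}$ of $U$ satisfies $\deg f^m(U_\lambda)=|A\circ f^{-m}|$ for all $m\in\zz$. By Lemma~\ref{bounded} and \eqref{growth}, this sequence has a rational exponential growth rate $\rho>1$ in at least one direction. But $\rho$ is the modulus of an eigenvalue of an element of $\operatorname{GL}(\Lambda)$, so $\rho^2$ is an algebraic unit. This is a contradiction.
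\end{proof}

\section{Weighted Green functions}

In this section, $V$ is an arbitrary irreducible hypersurface. We attach a compactification of $V$ to each pair of weights, and then we choose the weights.

Let $r,s$ be coprime positive integers. Let $\ww$ be the weighted projective space with coordinates $[t:z:w]$, where $t$ has weight $1$, $z\in\af^n$ has weight $r$ and $w\in\af^n$ has weight $s$. It contains $\af^{2n}$ as the complement of $H=\{t=0\}$, and it is smooth where $z\neq0$ and $w\neq0$. We give the $\qq$-line bundle $\ox(1)$ the nef metric defined by
\[
\|(t,z,w)\|_v=\max\bigl(|t|_v,|z|_v^{1/r},|w|_v^{1/s}\bigr).
\]
The map $F$ extends to the rational map
\[
[t:z:w]\mapsto\bigl[t^D:t^{rD}f^a(z/t^r):t^{sD}f^{-b}(w/t^s)\bigr].
\]
Where it is defined, it sends $H$ into the irreducible $(n-1)$-dimensional variety
\[
J=\{[0:z:w]~|~z\in\widehat I_-,\ w\in\widehat I_+\}.
\]
Since $I_+\cap I_-=\emptyset$, the map $F$ is a morphism near $J$. It restricts to an endomorphism of $J$ with $F^*\ox(1)=\ox(D)$, whose canonical height we denote by $\widehat h_J$.

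Let $J^\circ\subset J$ be the open set where $z\neq0$ and $w\neq0$. The projection
\[
\varpi:J^\circ\to B:=I_-\times I_+
\]
is a torsor under $\gm^2/\{(\lambda^r,\lambda^s)\}$, which we identify with $\gm$ by $(\lambda_1,\lambda_2)\mapsto\lambda_1^s/\lambda_2^r$. We have $F(\lambda y)=\lambda^DF(y)$. The induced endomorphism $F_B$ of $B$ is polarized of degree $D$, and $\dim B=e$. A \emph{multisection} is an irreducible hypersurface of $J$ which meets $J^\circ$ and dominates $B$.

We call $m\ge1$ \emph{admissible} if $D^{-m}\le r/s\le D^m$.

\begin{lem}
If $m$ is admissible, the closure $\ol\Gamma_m\subset\ww$ satisfies $\ol\Gamma_m\cap H\subset J$.
\end{lem}
\begin{proof}
Suppose that $(z_k,w_k)=F^m(x_k,x_k)$ tends to $[0:z:w]$ with $z\notin\widehat I_-$. Then $|w_k|=O(|z_k|^{s/r})$, and $z_k$ tends to a point at infinity outside $I_-$. So $|x_k|\asymp|z_k|^{d_-^{am}}$ and $x_k$ tends to a point of $I_+$. Hence $|w_k|\asymp|x_k|^{D^m}\gg|z_k|^{2D^m}$, which contradicts $s/r\le D^m$. The case $w\notin\widehat I_+$ is symmetric.
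\end{proof}

So $F:\ol\Gamma_m\to\ol\Gamma_{m+1}$ is a finite birational morphism for admissible $m$, and these varieties have a common normalization $X$. Let $\phi_m:X\to\ww$ be the induced finite morphisms. The ample $\qq$-line bundle $L=D^{-m}\phi_m^*\ox(1)$ and the effective $\qq$-divisor $\partial X=D^{-m}\phi_m^*H$ do not depend on $m$. Put
\[
G_v=\max(G_v^+/r,\ G_v^-/s).
\]
For $r=s=1$, the maps $x\mapsto F^m(x,x)$ extend to $\pp^n$, and the following metric is the pullback of the one constructed by Lee \cite{Le} on $\ox_{\pp^n}(1)$.

\begin{prop}\label{metric}
Over a number field or a function field, the metrics pulled back by $\phi_m$ converge uniformly to a nef adelic metric $\ol L$, for which $G_v$ is the Green function of $\partial X$. On $\partial X$, its height is $D^{-m}\widehat h_J\circ\phi_m$. Over $\cc$, we have $L^{n-1}=\int_V(dd^cG)^{n-1}$.
\end{prop}
\begin{proof}
By \eqref{green}, we have, uniformly in $x$ and $m$,
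\begin{align*}
\log^+|f^{am}(x)|_v&=\max(D^mG_v^+,\ d_-^{-am}G_v^-)(x)+O_v(1),\\
\log^+|f^{-bm}(x)|_v&=\max(d_+^{-bm}G_v^+,\ D^mG_v^-)(x)+O_v(1).
\end{align*}
For admissible $m$, we get
\begin{equation}\label{uniform}
D^{-m}\log\|(1,F^m(x,x))\|_v=G_v(x)+O_v(D^{-m}),
\end{equation}
with no error at almost all places. Since $X\setminus\partial X$ is dense, the metrics converge uniformly on $X$. On $\partial X$, this is the limit which defines $\widehat h_J$. The last formula holds because the Monge--Amp\`ere measure of a continuous metric gives no mass to $\partial X$.
\end{proof}

\begin{prop}\label{weights}
\begin{enumerate}
\item We have $\deg f^j(V)\asymp\max(d_-^j,d_+^{-j})$ for $j\in\zz$.
\item There are coprime weights $r,s$ and a component $E$ of $\partial X$ such that $\phi_m(E)$ is a multisection for admissible $m$.
\end{enumerate}
\end{prop}
\begin{proof}
For positive rational numbers $r,s$, define
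\[
M_V(r,s)=r^ps^q\int_V\bigl(dd^c\max(G^+/r,G^-/s)\bigr)^{n-1}.
\]
This function is homogeneous of degree one, and $M_V(1,1)=\deg V$. Since $d_+^p=d_-^q$, we have
\begin{equation}\label{shift}
M_{f^j(V)}(r,s)=M_V(d_+^{-j}r,\ d_-^js).
\end{equation}

Choose linear maps $\af^n\to\af^p$ and $\af^n\to\af^q$ whose kernels meet $\widehat I_-$ and $\widehat I_+$, respectively, only at $0$. Their product $\Pi$ extends to a morphism from $\af^{2n}\cup J$ to the weighted compactification of $\af^p\times\af^q$, on which $\ox(1)^n=r^{-p}s^{-q}$. It is finite on $\ol\Gamma_m$ for admissible $m$. Let $N_m$ be a polynomial on $\af^p\times\af^q$ with divisor $\Pi_*\Gamma_m$. It does not depend on the weights. By the projection formula and Proposition~\ref{metric},
\begin{equation}\label{newton}
M_V(r,s)=D^{-m(n-1)}\max_{(i,k)}(ir+ks)\qquad\text{if }D^{-m}\le r/s\le D^m,
\end{equation}
where $(i,k)$ runs over the bidegrees of the monomials of $N_m$. So $M_V$ is convex, locally piecewise linear, and nondecreasing in each variable.

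We claim that $M_V$ is not linear. Suppose $M_V=\alpha r+\beta s$. By \eqref{shift}, and by \eqref{newton} for $f^j(V)$ with $m=1$, the numbers $\alpha d_+^{-j}$ and $\beta d_-^j$ lie in $D^{1-n}\zz$ for all $j\in\zz$. So $\alpha=\beta=0$, which contradicts $\deg V>0$.

Thus $M_V$ has two distinct linear pieces. Both are minorants of $M_V$, so they are not proportional. Hence $M_V(r,s)\ge c\max(r,s)$ for some $c>0$. We also have $M_V(r,s)\le\max(r,s)\deg V$, and (1) follows from \eqref{shift}.

For (2), choose $m$ and coprime $r,s$ for which two bidegrees attain the maximum in \eqref{newton}. Then the part of $N_m$ of highest weight has an irreducible factor which is not bihomogeneous. Its zero locus is $\Pi(\phi_m(E))$ for a component $E$ of $\partial X$. So the cone over $\phi_m(E)$ is a hypersurface of $\widehat I_-\times\widehat I_+$ which is not $\gm^2$-invariant. Therefore $\phi_m(E)$ meets $J^\circ$ and dominates $B$. This property does not depend on the admissible $m$, because $F_B$ is finite and surjective.
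\end{proof}

From now on, we fix such $r,s$ and $E$, unless we say otherwise. The next two sections deduce the following two properties from the hypotheses of Theorems A and B.
\begin{itemize}
\item[(P1)] The measure $(dd^cG)^{n-1}$ on $V(\cc)$ is supported on $\{G=0\}$.
\item[(P2)] The multisection $\phi_m(E)$ is preperiodic under $F$.
\end{itemize}

\section{Small points at infinity}

In this section, everything is defined over a number field.

\begin{prop}\label{boundary}
Suppose that $V$ has small points for $\widehat h_f$. Then {\rm (P1)} holds, and for admissible $m$ every component of $\ol\Gamma_m\cap H$ has small points for $\widehat h_J$.
\end{prop}
\begin{proof}
Since $G_v\le G_v^++G_v^-$, the variety $X$ has small points for $\ol L$. By Theorem~\ref{arith},
\[
0=\ol L^n=\ol L^{n-1}\cdot\partial X+\sum_v\int G_v\,c_1(\ol L)_v^{n-1}.
\]
All terms are nonnegative, so they all vanish. This gives (P1). It also shows that each component of $\partial X$ has height zero, and hence has small points.
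\end{proof}

In general, a subvariety with small points for a polarized endomorphism need not be preperiodic. For multisections we can prove that it is, because the ratio of two multisections takes values in $\gm$.

\begin{thm}\label{multi}
There is an integer $N\ge1$, depending only on $n$, with the following property. If a multisection $Y$ has small points for $\widehat h_J$, then $F^N(Y)=\zeta Y$ for a root of unity $\zeta$. In particular, $Y$ is preperiodic.
\end{thm}
\begin{proof}
Let $\widetilde G_v^+$ and $\widetilde G_v^-$ be the homogeneous Green functions of the leading forms of $f^a$ on $\widehat I_-$ and of $f^{-b}$ on $\widehat I_+$. For $y=[0:z:w]\in J^\circ(\qb)$, put $\alpha_v=\widetilde G_v^+(z)/r$ and $\beta_v=\widetilde G_v^-(w)/s$. Then $\widehat h_J(y)=\sum_v\max(\alpha_v,\beta_v)$. The sum $h_B(y)=\sum_v(\alpha_v+\beta_v)$ is the canonical height of $\varpi(y)$ for a polarization of $F_B$. Define
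\[
\eta(y)=\sum_v|\alpha_v-\beta_v|=2\widehat h_J(y)-h_B(y).
\]
Replacing $y$ by $\lambda y$ adds $\frac1{rs}\log|\lambda|_v$ to $\alpha_v-\beta_v$. So
\begin{equation}\label{ratio}
2h(\lambda)\le rs\bigl(\eta(y)+\eta(\lambda y)\bigr).
\end{equation}
We call a multisection \emph{balanced} if there is a $c>0$ such that, for every $\epsilon>0$, the inequality $\eta\le c\,h_B+\epsilon$ holds on a dense open subset of it. Since $F$ multiplies both $\eta$ and $h_B$ by $D$, a multisection is balanced if its image under $F$ is.

\begin{claim}\label{bal}
$Y$ is balanced.
\end{claim}
\begin{proof}[Proof of Claim~\ref{bal}]
On the closure of the graph of $\varpi|_Y$, let $\ol M,\ol N$ be the nef adelic $\qq$-line bundles which define $\widehat h_J$ and $h_B$. Then $M+N$ is ample. Since $h_B\le2\widehat h_J$, Theorem~\ref{arith}(1) gives $(\ol M+\ol N)^{e+1}=0$. So $\ol M^i\cdot\ol N^{e+1-i}=0$ for all $i$. As $Y$ dominates $B$, we can choose an integer $c$ with $c\,N^e>e\,N^{e-1}\cdot M$. Let $\ol N'$ be $c\ol N$ with the archimedean metrics rescaled so that heights increase by $\epsilon$. Then
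\[
\ol N'^{\,e+1}-(e+1)\ol N'^{\,e}\cdot\ol M=(e+1)\,\epsilon\,c^{e-1}\bigl(c\,N^e-e\,N^{e-1}\cdot M\bigr)>0.
\]
By Theorem~\ref{arith}(3), we have $\widehat h_J\le c\,h_B+\epsilon$ outside a divisor.
\end{proof}

Let $\Omega$ be an algebraic closure of $\qb(B)$ and let $b_0\in B(\Omega)$ be the generic point. A \emph{section} is a point of $J^\circ(\Omega)$ above $b_0$. Its Zariski closure over $\qb$ is a multisection, and we call the section balanced if its closure is. Modulo roots of unity, the sections form an affine space over the $\qq$-vector space $\Omega^*/\mu_\infty$. Let $\mathcal A$ be the affine span of the balanced sections.

\begin{claim}\label{rank}
We have $\dim\mathcal A\le e$, and the direction space of $\mathcal A$ meets $\qb^*/\mu_\infty$ trivially.
\end{claim}
\begin{proof}[Proof of Claim~\ref{rank}]
Let $y_0,\dots,y_k$ be balanced sections and write $y_i=u_iy_0$. Then $u=(u_1,\dots,u_k)$ is a rational map from a finite cover of $B$ to $\gm^k$. The variety $B$ has small points for $h_B$. So, by \eqref{ratio}, the closure of the image of $u$ has small points for the Weil height. By Zhang's theorem \cite[Theorem 6.2]{Z2}, it is a torsion translate of a subtorus, and its dimension is at most $e$. Hence the $u_i$ generate a group of rank at most $e$, in which every constant is a root of unity.
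\end{proof}

Extend $F_B^*:\qb(B)\to\qb(B)$ to an automorphism $\tau$ of $\Omega$, so that $\tau(b_0)=F_B(b_0)$. For a section $y$, there is a section $F^\sharp y$, unique up to $D$-th roots of unity, with
\[
F(F^\sharp y)=\tau(y).
\]
We have $F^\sharp(uy)=\tau(u)^{1/D}F^\sharp y$, so $F^\sharp$ is an injective affine map. It preserves balanced sections, because $y$ and $\tau(y)$ have the same closure. By Claim~\ref{rank}, it restricts to an automorphism of $\mathcal A$.

\begin{claim}\label{order}
$F^\sharp$ has finite order on $\mathcal A$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{order}]
We replace $B$ by its normalization and pull back the torsor. Let $Q$ be a prime divisor of $B$ and let $\nu$ extend $\ord_Q$ to $\Omega$. Let $\nu(y)$ be the valuation of the coordinate of $y$ in a trivialization of the torsor at the generic point of $Q$. This defines an affine function $\nu:\mathcal A\to\qq$. Let $\mathcal N_Q$ be the set of the functions obtained from $Q$.

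The group $\operatorname{Gal}(\Omega/\qb(B))$ acts on $\mathcal A$ through a finite quotient, and it permutes $\mathcal N_Q$ transitively. So $\mathcal N_Q$ is finite, and it equals $\{0\}$ if it contains $0$. The set $\Sigma$ of those $Q$ with $\mathcal N_Q\ne\{0\}$ is finite, because $\mathcal A$ is spanned by finitely many sections. Moreover, the finite set $\mathcal N=\bigcup_Q\mathcal N_Q$ separates the points of $\mathcal A$. Indeed, if $\nu(u)=0$ for all $\nu$, then the coefficients of the minimal polynomial of $u$ have no poles on $B$. So $u$ is constant, and Claim~\ref{rank} applies.

Let $\rho_Q$ be the ramification index of $F_B$ along $Q$. Then $\nu'=\rho_Q^{-1}\nu\circ\tau$ extends $\ord_{F_B(Q)}$. In local trivializations, $F$ is the $D$-th power times a unit. So
\begin{equation}\label{ram}
\nu\circ F^\sharp=\frac{\rho_Q}{D}\,\nu'\qquad\text{on }\mathcal A.
\end{equation}
Hence $Q\in\Sigma$ if and only if $F_B(Q)\in\Sigma$. Since $F_B$ is surjective, it permutes $\Sigma$. So there is a $k\ge1$ such that $(F_B^k)^*Q$ is a multiple of $Q$ for every $Q\in\Sigma$. Taking degrees with respect to the polarization, we find that this multiple is $D^kQ$. By \eqref{ram}, composition with $(F^\sharp)^k$ permutes $\mathcal N$. So a power of $F^\sharp$ fixes every function in $\mathcal N$, and this power is the identity.
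\end{proof}

The orders of the torsion elements of $\operatorname{GL}_{n-1}(\qq)$ divide an integer $N$ which depends only on $n$. Let $y$ be a section with closure $Y$. By the three claims, $(F^\sharp)^Ny=y$ in $\mathcal A$. So $F^N(y)=\zeta\tau^N(y)$ for a root of unity $\zeta$, and $F^N(Y)=\zeta Y$. Every $F^{Nk}(Y)$ is then a translate of $Y$ by a power of $\zeta$.
\end{proof}

\begin{cor}\label{numberfield}
If $V$ has small points for $\widehat h_f$, then {\rm (P1)} and {\rm (P2)} hold.
\end{cor}

\section{Specialization}

In this section, $f$ and $V$ are defined over $\cc$, and the periodic points of $f$ are Zariski dense in $V$. Fix an admissible $m$ and let $Y=\phi_m(E)$. We view $(f,V,Y)$ as the fiber, at a generic point $\xi_0\in S(\cc)$, of a family over a smooth irreducible affine variety $S$ over $\qb$. By Corollary~\ref{numberfield}, we may assume $\dim S>0$. We shrink $S$ so that the following hold for every $\xi$: the map $f_\xi$ is a regular automorphism with degrees $d_\pm$, the hypersurface $V_\xi$ is geometrically integral of degree $\deg V$, and $Y_\xi$ is a multisection contained in $\ol\Gamma_{m,\xi}\cap H$.

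Periodic points may collide under specialization. The next lemma shows that small points survive.

\begin{lem}\label{special}
For every $\xi\in S(\qb)$, the hypersurface $V_\xi$ has small points for $\widehat h_{f_\xi}$.
\end{lem}
\begin{proof}
In this proof we use the weights $r=s=1$, that is, Lee's metric on the closure $\ol V_\xi\subset\pp^n$. Its height lies between $\frac12\widehat h_{f_\xi}$ and $\widehat h_{f_\xi}$. Suppose that the lemma is false. Then $\ol L^n>0$. Apply Theorem~\ref{arith}(3), with $\ol M$ a trivial bundle of small positive height. We get a polynomial $A$ over a number field, nonzero on $V_\xi$, and constants $c_v$, almost all zero, such that
\[
\textstyle\sum_vc_v<0,\qquad \log|A|_v\le c_v\quad\text{on }V_{\xi,v}^{\rm an}\cap\{G_v=0\}.
\]

Fix local coordinates on $S$ at $\xi$. After increasing finitely many $c_v$ slightly, so that still $\delta:=-\sum_vc_v>0$, we can find open polydiscs $\mathbb D_v$ about $\xi$, of radii $\rho_v\le1$ almost all equal to $1$, such that
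\begin{equation}\label{nearby}
\log|A(x)|_v\le c_v\quad\text{for all }\xi'\in\mathbb D_v\text{ and all periodic }x\in V_{\xi'}.
\end{equation}
Indeed, the Nullstellensatz over $\ox(S)$ gives $R_v$ such that $\max(|f_{\xi'}(x)|_v,|f_{\xi'}^{-1}(x)|_v)>|x|_v$ whenever $|x|_v>R_v$ and $\xi'$ is near $\xi$. So all periodic orbits lie in the ball of radius $R_v$. For almost all $v$, we can take $R_v=1$ on the whole residue polydisc, and $A$ is integral. For each of the other places, consider the pairs $(\xi',x)$ with $x\in V_{\xi'}$ whose full orbit stays in that ball. Over a small closed polydisc, they form a compact subset of the (Berkovich) analytic space. Its fiber over $\xi$ lies in $\{G_v=0\}$, so \eqref{nearby} holds for small $\rho_v$.

Now let $\nu=\ord_\xi$, a place of the function field $\qb(S)$ on a projective model of the blowup at $\xi$. Take a generic sequence of periodic points on the generic fiber $\ol V$. They have height zero, so $\ol V$ has height zero by the fundamental inequality \cite[\S5]{Gu}. By Gubler's theorem \cite[Theorem 1.1]{Gu}, their Galois orbits equidistribute at $\nu$ to the normalized measure $c_1(\ol L)_\nu^{n-1}$. Since $f$ has good reduction at $\nu$ and $V_\xi$ is integral, this is the Dirac mass at the Gauss point of $\ol V$, where $|A|=1$.

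Fix $\epsilon>0$. Let $x_1,\dots,x_k$ be one of these Galois orbits, and let $j$ be the number of indices $i$ with $\nu(A(x_i))\le\epsilon$. Then $j/k\to1$ along the sequence. Let $\Theta$ be the $j$-th elementary symmetric function of the $A(x_i)$. It is regular on $S$, because periodic points are integral at places of good reduction. Exactly one of its terms has minimal valuation, so $\nu(\Theta)\le\epsilon k$. Hence $\Theta$ has a nonzero Taylor coefficient at $\xi$ of order at most $\epsilon k$. We bound this algebraic number at each place by \eqref{nearby} and Cauchy's inequality. The product formula gives
\[
0\le\log\binom kj-\delta j+\epsilon k\sum_v\log\frac1{\rho_v}.
\]
Divide by $k$, let $j/k\to1$, and then let $\epsilon\to0$. We get $\delta\le0$, a contradiction.
\end{proof}

\begin{prop}\label{complex}
If the periodic points of $f$ are Zariski dense in $V$, then {\rm (P1)} and {\rm (P2)} hold.
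\end{prop}
\begin{proof}
Let $\chi$ be a test function on $\cc^n$. By \eqref{uniform}, $G_\xi(x)$ is jointly continuous. So
\[
\xi\mapsto\int\chi\,G_\xi\,(dd^cG_\xi)^{n-1}\wedge[V_\xi]
\]
is continuous on $S(\cc)$. It vanishes on the dense set $S(\qb)$ by Lemma~\ref{special} and Proposition~\ref{boundary}. This proves (P1) at $\xi_0$.

The set $\Xi=\{(\xi,\zeta)\in S\times\gm~|~F_\xi^N(Y_\xi)=\zeta Y_\xi\}$ is constructible over $\qb$. By Theorem~\ref{multi}, its fiber over any $\xi\in S(\qb)$ contains a root of unity. The stabilizer of $Y_\xi$ in $\gm$ is finite, so this fiber consists of roots of unity. Thus $\Xi$ maps onto $S$, and its image in $\gm$ is a finite set of roots of unity. This proves (P2) at $\xi_0$.
\end{proof}

\section{Stable curves and an auxiliary polynomial}

In this section, we work over $\cc$ and prove the following theorem.

\begin{thm}\label{nondense}
If {\rm (P1)} and {\rm (P2)} hold, then $\Delta$ lies in a proper $F$-periodic closed subset of $\af^{2n}$.
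\end{thm}

Replacing $F$ by an iterate does not change $X$, $L$ or $E$. So we may assume that $\phi_m(E)=Y$ for all $m\ge m_0$, where $m_0$ is admissible and $F(Y)=Y$.

Near $J^\circ$, the function
\[
\widetilde G(t,z,w)=\max\bigl(G^+(z/t^r)/r,\ G^-(w/t^s)/s\bigr)+\log|t|
\]
extends continuously across $t=0$ and is plurisubharmonic. We use the same symbol for its restriction to a local chart of $\ww$. On $J$ it is a potential of the canonical metric. So $\mu=(dd^c\widetilde G|_J)^{n-1}$ is a multiple of the equilibrium measure of $F|_J$. It is invariant under the unit circle in $\gm$.

We call a point $y\in Y\cap J^\circ$ \emph{good} if it is a smooth point of $J$, lies in the support of $\mu$, and is a repelling periodic point of $F|_J$.

\begin{lem}\label{good}
\begin{enumerate}
\item The good points are Zariski dense in $Y$.
\item There are $c>0$ and a dense open set $Y^\circ\subset Y$ such that $E\cap\phi_m^{-1}(y)$ has at least $cD^{me}$ points, for all $y\in Y^\circ$ and $m\ge m_0$.
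\end{enumerate}
\end{lem}
\begin{proof}
(1) On a resolution of $J$, the map $F$ has dominant topological degree. By \cite[Theorem 1.1]{DNT}, its repelling periodic points in the support of $\mu$ equidistribute to the equilibrium measure. So such points $y'$ are Zariski dense in the smooth locus of $J^\circ$. Take $y'$, of period $k$, such that $Y$ meets the fiber $\gm y'$ in a nonempty finite set. This set is mapped into itself by $F^k$, so it contains a periodic point $y=\lambda y'$. Since $F^k(\lambda y')=\lambda^{D^k}y'$, the number $\lambda$ is a root of unity. So $y$ is in the support of $\mu$. It is repelling along the fiber and on the base, hence it is good. The points $\varpi(y)$ so obtained are dense in $B$, and $\dim Y=\dim B$.

(2) Let $\psi=F|_Y$. Let $Y_0\subsetneq Y$ be a closed set outside which every point has $D^e$ preimages. By B\'ezout's theorem, $\psi^{-j}(y)\cap Y_0$ has at most $CD^{j(e-1)}$ points. It is empty if $y\notin\psi^j(Y_0)$. Also,
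\[
\#\psi^{-j-1}(y)\ge D^e\bigl(\#\psi^{-j}(y)-\#(\psi^{-j}(y)\cap Y_0)\bigr).
\]
Choose $l$ with $C\sum_{j\ge l}D^{-j}\le\frac12$. For $y\notin\bigcup_{j<l}\psi^j(Y_0)$, we get $\#\psi^{-j}(y)\ge\frac12D^{je}$ for all $j$. Now use $\phi_m=F^{m-m_0}\circ\phi_{m_0}$.
\end{proof}

Let $\mathcal I$ be the ideal sheaf of $J$ in $\ww$. Near $J^\circ$, we have
\begin{equation}\label{ideal}
F^*\mathcal I\subset\ox(-H),\qquad F^*H=DH.
\end{equation}
Let $y$ be a good point and let $F^k(y)=y$ with $k\ge2$. By \eqref{ideal}, the differential of $F^k$ at $y$ maps $T_y\ww$ into $T_yJ$. So $y$ is a saddle point. Its local stable manifold $W_y$ is smooth of dimension $n+1$ and meets $J$ transversally at $y$.

The next lemma adapts the argument by which Buff \& Epstein \cite{BE} put Misiurewicz parameters in the support of the bifurcation measure.

\begin{lem}\label{curve}
Let $y$ be a good point, let $m>m_0$, and let $x\in X$ satisfy $\phi_m(x)=y$. Then there is a holomorphic germ $\gamma:(\cc,0)\to(X,x)$, not contained in $\partial X$, such that $\phi_m\circ\gamma$ takes values in $W_y$. If $k_\gamma=\ord_0\gamma^*\phi_m^*H$, then every function on $W_y$ which vanishes at $y$ vanishes to order at least $k_\gamma/D$ along $\phi_m\circ\gamma$.
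\end{lem}
\begin{proof}
Choose coordinates $(u,u')\in\cc^{n-1}\times\cc^{n+1}$ at $y$ with $W_y=\{u=0\}$ and $J=\{u'=0\}$. For a suitable norm, a constant $\kappa>1$ and a small product of balls $\mathbb B=\{|u|<\rho,\ |u'|<\rho\}$, we have
\[
|u\circ F^k|\ge\kappa|u|,\qquad|u'\circ F^k|\le\tfrac12|u'|\qquad\text{on }\ol{\mathbb B}.
\]
The images of $\{G=0\}$ under all the $\phi_i$ lie in one compact subset of $\cc^{2n}$, and we take $\mathbb B$ disjoint from it.

Suppose that $x$ is isolated in $\phi_m^{-1}(W_y)$. Take a small neighborhood $U$ of $x$ such that $\phi_m(\ol U)\subset\mathbb B$ and $u\circ\phi_m\ne0$ on $\partial U$. Put
\[
U_j=\{x'\in U~|~\phi_{m+ki}(x')\in\mathbb B\text{ for }0\le i\le j\},\qquad\psi_j=u\circ\phi_{m+kj}.
\]
On $U_j$ we have $|\psi_i|\le\kappa^{i-j}|\psi_j|$ for $i\le j$. So $\psi_j:U_j\to\{|u|<\rho\}$ is proper as soon as $\kappa^{-j}\rho<\min_{\partial U}|\psi_0|$. Since $\dim X=n-1$, it is then a branched covering, of some degree $\delta_j\ge1$.

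The plurisubharmonic functions $g_j=\widetilde G\circ\phi_{m+kj}$ and $g_j'=\widetilde G(\psi_j,0)$ on $U_j$ are uniformly bounded, and $\epsilon_j:=\sup|g_j-g_j'|$ tends to $0$. By (P1), we have $(dd^cg_j)^{n-1}=0$. For a test function $\chi\ge0$ on the ball with $\chi(0)>0$, we get
\[
\delta_j\int\chi\,d\mu=\sum_{i=0}^{n-2}\int_{U_j}(g_j'-g_j)\,dd^c(\chi\circ\psi_j)\wedge(dd^cg_j')^i\wedge(dd^cg_j)^{n-2-i}.
\]
As in the proof of the Chern--Levine--Nirenberg inequality, integrate by parts $n-2$ more times, against cut-off functions pulled back by $\psi_j$. This bounds the right side by a constant times $\epsilon_j\int_{U_j}\psi_j^*(dd^c|u|^2)^{n-1}$, which is $O(\epsilon_j\delta_j)$. So $\int\chi\,d\mu=0$, although $y$ is in the support of $\mu$.

Hence $\phi_m^{-1}(W_y)$ contains a nonconstant germ $\gamma$ through $x$. It is not contained in $\partial X$, because $\phi_m$ is finite, $\phi_m(\partial X)\subset J$ and $J\cap W_y=\{y\}$. By transversality, $\mathcal I$ generates the maximal ideal of $W_y$ at $y$. So the last assertion follows from \eqref{ideal} and $\phi_m=F\circ\phi_{m-1}$.
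\end{proof}

We will use the Waldschmidt--Skoda inequality \cite{W}: if an effective divisor of degree $\delta$ on $\pp^e$ has multiplicity at least $k\ge1$ at each point of a finite set, then this set lies on a hypersurface of degree at most $e\delta/k$.

\begin{proof}[Proof of Theorem~\ref{nondense}]
Fix a finite morphism $\theta:Y\to\pp^e$ given by a multiple of $\ox(1)$. Let $\ell$ be a positive multiple of $rs$. We first fix two constants, independent of $\ell$ and $m$.

Suppose that $A\in H^0(\ww,\ox(\ell))$ and $m>m_0$ satisfy $\phi_m^*A\neq0$. Write $\dv(\phi_m^*A)=iE+R$, where $R$ is effective and does not contain $E$. This divisor has $L$-degree $\ell D^mL^{n-1}$. So there is an integer $C_1$ with
\begin{equation}\label{C1}
iE\le C_1\ell\,\phi_m^*H.
\end{equation}
Embed $X$ by a fixed multiple of $L$. By taking cones over the components of $R$, we find a form of degree $O(\ell D^m)$ which vanishes on $R$ but not on $E$. It cuts out an effective Cartier divisor $\mathcal D$ on $E$ which contains $R\cap E$. By the projection formula, there is a constant $C_2$ with
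\begin{equation}\label{C2}
\deg(\theta\circ\phi_m)_*\mathcal D\le C_2\ell D^{me}.
\end{equation}

Now we construct $A$. By Lemma~\ref{good}, there is a set $T\subset Y^\circ$ of $O(\ell^e)$ good points such that $\theta(T)$ lies on no hypersurface of degree at most $eC_2\ell/c$. We require that $A|_{W_y}$ vanish at $y$ to order greater than $C_1D\ell$, for each $y\in T$. This imposes
\[
O(\ell^e\cdot\ell^{n+1})=O(\ell^{2n-1})
\]
linear conditions on a space of dimension $\asymp\ell^{2n}$. So there is a solution $A\ne0$ when $\ell$ is large.

We claim that $\phi_m^*A=0$ for all $m>m_0$. Suppose not. Let $y\in T$ and $x\in E\cap\phi_m^{-1}(y)$, and let $\gamma$ be given by Lemma~\ref{curve}. Then $\phi_m^*A$ vanishes along $\gamma$ to order greater than $C_1\ell k_\gamma$. If $x\notin R$, then \eqref{C1} and the normality of $X$ show that this order is at most $C_1\ell k_\gamma$. So $x\in R$. Thus $\mathcal D$ passes through all the points of $E\cap\phi_m^{-1}(y)$, and each of them contributes a branch of $(\theta\circ\phi_m)_*\mathcal D$ through $\theta(y)$. So this divisor has multiplicity at least $cD^{me}$ at every point of $\theta(T)$. By \eqref{C2} and the Waldschmidt--Skoda inequality, this contradicts the choice of $T$.

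Hence the Zariski closure $Z_0$ of $\bigcup_{m>m_0}\Gamma_m$ is a proper subset of $\af^{2n}$, and $F(Z_0)\subset Z_0$. The decreasing sequence $F^j(Z_0)$ is stationary and $F$ is an automorphism. So $F(Z_0)=Z_0$, and $\Delta\subset Z_0$.
\end{proof}

\section{Invariant correspondences}

In this section, we assume that $\Delta$ lies in a proper $F$-periodic closed set. Let $Z$ be the smallest such set. It is irreducible, and we replace $F$ by an iterate so that $F(Z)=Z$. Let $c=2n-\dim Z\ge1$. The closure of each projection of $Z$ to $\af^n$ is periodic and contains $V$. By Lemma~\ref{bounded}, both projections are dominant. So $\cc(z)$ and $\cc(w)$ are subfields of $\cc(Z)$, and we put
\[
\mathcal K=\cc(z)\cap\cc(w).
\]
We first show that $Z$ comes from a common factor of $f^a$ and $f^{-b}$. The use of purity below follows \cite{GZ}. The argument with tangent spaces is a form of the jet method of Pillay \& Ziegler \cite{PZ}.

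\begin{prop}\label{factor}
The field $\mathcal K$ is algebraically closed in $\cc(Z)$ and has transcendence degree $c$.
\end{prop}
\begin{proof}
The algebraic closure of $\cc(z)$ in $\cc(Z)$ is stable under $F^*$. So the branch locus of the corresponding normal cover of $\af^n$ is invariant under $f^a$. By Lemma~\ref{bounded} and purity, the cover is \'etale, hence trivial. The same holds for $\cc(w)$, and the first assertion follows. It also follows that the general fibers
\[
Z_z=\{w~|~(z,w)\in Z\},\qquad Z^w=\{z~|~(z,w)\in Z\}
\]
are irreducible, of dimension $n-c$. They are bounded, because their iterates are again fibers. If $c=n$, we are done, so we assume $c<n$.

On the $F$-invariant open set where the first projection is smooth, define the Gauss map $\mathcal G(z,w)=T_wZ_z$. Represent it, as a rational map in Pl\"ucker coordinates, by a fixed tuple of polynomials. It satisfies
\[
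\mathcal G\bigl(F^m(z,w)\bigr)=df^{-bm}_w\,\mathcal G(z,w).
\]
Suppose that $\mathcal G$ is not constant on a very general fiber $Z^w$. Let $U\subset Z^w$ be the closure of a component of the preimage of a general hyperplane. The linear map $df_w^{-bm}$ does not depend on $z$. So, for every $m\in\zz$, the variety $f^{am}(U)$ is again a component of the preimage of a hyperplane, in the fiber over $f^{-bm}(w)$. By B\'ezout's theorem, $U$ is bounded. It has codimension one in $Z^w$, which contradicts Lemma~\ref{bounded}.

So $T_wZ_z$ depends only on $w$, and the general $Z_z$ is an integral variety of a distribution of rank $n-c$. Only one such variety of dimension $n-c$ passes through a general point $w$. Hence the Chow point of $Z_z$ is a rational function both of $z$ and of $w$, and its coordinates lie in $\mathcal K$. As a function of $w$, it has fibers of dimension $n-c$. Conversely, every element of $\mathcal K$ is constant on the general $Z_z$. So the transcendence degree is $c$.
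\end{proof}

\begin{prop}\label{two}
We have $d_+=d_-$, $n$ is even, and $c=2$.
\end{prop}
\begin{proof}
Let $Z'\subset Z$ be a component of a general level set of a nonconstant element of $\mathcal K$. The closures of its two projections are hypersurfaces $V_1,V_2$, and $Z'$ is a component of $Z\cap(V_1\times\af^n)$. By B\'ezout's theorem,
\[
\deg f^{-bm}(V_2)\le\deg F^m(Z')\le\deg Z\cdot\deg f^{am}(V_1).
\]
Let $m\to+\infty$. Proposition~\ref{weights}(1) gives $d_+^b\le d_-^a$, and by symmetry $d_+^b=d_-^a$. Since also $d_+^a=d_-^b$, we get $d_+=d_-$. So $a=b$ and $p=q$, and $n$ is even. By Lemma~\ref{bounded}, $n-c$ is even, so $c$ is even.

With the weights $r=s=1$, we see that $\deg\Gamma_m=D^{m(n-1)}\deg V$. On the other hand, $F^{-m}$ now has degree $D^m$, so $\Gamma_m$ is cut out in $Z$ by equations of degree $O(D^m)$. By B\'ezout's theorem, $\deg\Gamma_m=O(D^{m(\dim Z-n+1)})$. Hence $\dim Z\ge2n-2$, and $c=2$.
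\end{proof}

The involution $(z,w)\mapsto(w,z)$ conjugates $F$ to $F^{-1}$ and fixes $\Delta$. So it preserves $Z$, by minimality, and it induces an involution $\sigma^*$ of $\mathcal K$. We regard $\mathcal K$ as a subfield of $\cc(x)=\cc(\af^n)$ through the first projection, and let $g^*$ be the restriction of $(f^a)^*$. Then
\begin{equation}\label{reverse}
\sigma^*g^*\sigma^*=(g^*)^{-1},\qquad A(w)=(\sigma^*A)(z)\quad\text{on }Z\text{ for all }A\in\mathcal K.
\end{equation}

\begin{prop}\label{plane}
The ring $\mathcal R=\mathcal K\cap\cc[x]$ contains every factor of each of its nonzero elements. It has fraction field $\mathcal K$, and it is a polynomial ring in two variables.
\end{prop}
\begin{proof}
Let $A$ be an irreducible polynomial which occurs in the divisor of an element of $\mathcal K^*$. For the first two assertions, it is enough to show that $A\in\mathcal K$. The field $\mathcal K$ defines an $f^a$-invariant foliation of codimension two with algebraic leaves. Let $\Sigma$ be its singular locus. Outside $\Sigma$, the hypersurface $\{A=0\}$ is a union of leaves, because it is a component of the divisor of a first integral.

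Let $x$ be a periodic point in a small enough dense open set, with $A(x)\neq0$. The Zariski closure $U$ of the leaf through $x$ is periodic of dimension $n-2$, and $U\setminus\Sigma$ is this leaf. So the zeros of $A|_U$ lie in $U\cap\Sigma$. This set is periodic, so it has codimension at least two in $U$ by Lemma~\ref{bounded}. Hence $A|_U$ has no zeros, and it is constant by Lemma~\ref{periodic}(2). Such points $x$ are Zariski dense, so $dA$ vanishes along the foliation. Therefore $A$ is algebraic over $\mathcal K$, and $A\in\mathcal K$.

So $\mathcal R$ is a unique factorization domain with $\mathcal R^*=\cc^*$. It is finitely generated by Zariski's theorem \cite{Za}, since $\mathcal K$ has transcendence degree two. Let $\pi:\af^n\to T=\Spec\mathcal R$ be the natural map. No fiber of $\pi$ contains a hypersurface, because its equation would lie in $\mathcal R$ and divide a maximal ideal. So the smooth locus $T^\circ$ is dominated by a general plane of $\af^n$ minus a finite set. Hence $T^\circ$ has logarithmic Kodaira dimension $-\infty$.

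As $T$ is affine, $T^\circ$ contains no complete curve and its boundary is not negative definite. By the structure theorem of Miyanishi \& Tsunoda \cite{MT}, either $T^\circ$ contains an open cylinder $C_0\times\af^1$, or it contains an open set $T'\simeq(\af^2\setminus\Sigma')/\mathfrak G$, where $\Sigma'$ is finite and $\mathfrak G\ne1$ is a finite group acting freely. In the second case, $T'$ has only constant units, so $T\setminus T'$ is finite. Then $\pi^{-1}(T')$ is simply connected, and $\pi$ lifts to $\af^2\setminus\Sigma'$. This is impossible, because $\mathcal K$ is algebraically closed in $\cc(x)$.

So $T$ contains a cylinder, which we may take to be affine. It is then a principal open set $\{A_0\neq0\}$, and $A_0$ is constant along the factor $\af^1$. Multiplying the derivative along $\af^1$ by a power of $A_0$, we get a nonzero locally nilpotent derivation of $\mathcal R$. A factorial affine surface with only constant units and a nontrivial action of the additive group is isomorphic to $\af^2$ \cite[Theorem 1]{Mi}.
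\end{proof}

\begin{thmC}
If $\Delta$ lies in a proper $F$-periodic closed subset of $\af^{2n}$, then $\deg f=\deg f^{-1}$, $n$ is even, and $V$ is a mirror of $f$.
\end{thmC}
\begin{proof}
The first two assertions are in Proposition~\ref{two}. Proposition~\ref{plane} gives a dominant polynomial map $\pi:\af^n\to\af^2=\Spec\mathcal R$ and an automorphism $g$ of $\af^2$ with $\pi\circ f^a=g\circ\pi$. The preimage of an irreducible curve under $\pi$ is an irreducible hypersurface. By Lemma~\ref{bounded}, $g$ has no periodic curve and is of H\'enon type.

By \eqref{reverse}, the finitely generated ring $\sigma^*\mathcal R$ is invariant under $g^*$. So the finite set of curves along which its elements have poles is $g$-invariant, hence empty. Thus $\sigma^*$ comes from a polynomial involution $\sigma$ with $\sigma\circ g\circ\sigma=g^{-1}$. It is not the identity, because $g$ has infinite order.

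Let $P$ be an irreducible equation of $V$. Restricting \eqref{reverse} to $\Delta$, we see that $P$ divides $A-\sigma^*A$ for every $A\in\mathcal R$. One of these differences is nonzero, so $P\in\mathcal R$, and all the divisions take place in $\mathcal R$. Hence $V=\pi^{-1}(C)$ for a curve $C\subset\Fix\sigma$. An involution of $\af^2$ is conjugate to a linear one \cite{Ka}, so $\Fix\sigma$ is irreducible and equals $C$.
\end{proof}

\section{Application to periodic and small points}

We can now assemble the proofs of the main results.

\begin{thmB}
Let $f$ and $V$ be defined over a number field. If $V$ is not a mirror of $f$, then $\{x\in V(\qb)~|~\widehat h_f(x)<\epsilon\}$ is not Zariski dense in $V$ for some $\epsilon>0$. This applies to every $V$ if $n$ is odd or $\deg f\neq\deg f^{-1}$.
\end{thmB}
\begin{proof}
Suppose that $V$ has small points. By Corollary~\ref{numberfield}, Theorem~\ref{nondense} and Theorem~C, $V$ is a mirror, $n$ is even and $\deg f=\deg f^{-1}$.
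\end{proof}

\begin{thmA}
Let $f$ and $V$ be defined over $\cc$. The periodic points of $f$ are Zariski dense in $V$ if and only if $V$ is a mirror of $f$. In this case $\deg f=\deg f^{-1}$ and $n$ is even.
\end{thmA}
\begin{proof}
If the periodic points are dense in $V$, we apply Proposition~\ref{complex}, Theorem~\ref{nondense} and Theorem~C.

Conversely, let $V=\pi^{-1}(C)$ be a mirror, with $C=\Fix\sigma$. Only finitely many hypersurfaces are contracted to points by $\pi$, and $f^N$ permutes them. By Lemma~\ref{bounded} there are none, so $V$ dominates $C$. The curve $C$ contains infinitely many periodic points of $g$ \cite[Proposition 7.1]{DF}. The fibers of $\pi$ over these points are $f$-periodic, and their union is Zariski dense in $V$. By Lemma~\ref{periodic}(1), the periodic points of $f$ are Zariski dense in each of these fibers.
\end{proof}

\end{document}
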